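\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Invariant measures of infinitely renormalizable maps]{On invariant measures of infinitely renormalizable rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a rational map with an infinite nested sequence of simple renormalizations, and let $J_\infty$ be the set of points lying in small Julia sets of all levels. We prove that every invariant probability measure on $J_\infty$ has zero Lyapunov exponent and is carried by the postcritical set. Nothing is assumed about the combinatorics, the geometry or the number of critical points. For quadratic polynomials this was conjectured by Levin and Przytycki, who proved it when infinitely many renormalizations are satellite. As a consequence, the upper exponent at a critical value in $J_\infty$ is never positive, which answers a question of Weixiao Shen, and every infinitely renormalizable map $z^d+c$ has exponent zero at $c$.
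\end{abstract}

\maketitle

\section{Introduction}

We study a rational map $g$ of degree at least two on the set of points that survive infinitely many renormalizations. The basic example is an infinitely renormalizable quadratic polynomial $z^2+c$.

For real $c$, the postcritical set of such a polynomial is a Cantor set with a single invariant measure, whose Lyapunov exponent is zero; see \cite{FG}. For complex $c$ much less is known. The small Julia sets need not shrink to points, as the Douady--Hubbard examples show \cite{Mi0}, and a priori bounds have been established only for some classes of combinatorics; see \cite{Kahn, KKL} and the references there.

A \emph{renormalization} of $g$ of period $p$ is a restriction $g^p:U\to U'$ which is polynomial-like \cite{DH} and has connected filled Julia set. That is, $U\Subset U'$ are topological disks, the map is proper of degree at least two, and the set $K$ of points that never leave $U$ is connected. Each of the \emph{small Julia sets} $K,g(K),\dots,g^{p-1}(K)$ is then the filled Julia set of a polynomial-like restriction of $g^p$. The renormalization is \emph{simple} if any two of these $p$ sets either are disjoint or have exactly one common point, which is a repelling periodic point and separates neither of them. It is \emph{primitive} if they are all disjoint, and \emph{satellite} otherwise.

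We call $g$ \emph{infinitely renormalizable} if it has simple renormalizations of periods $p_1<p_2<\cdots$ with filled Julia sets $J_1\supset J_2\supset\cdots$, and we fix such a sequence. For $z^2+c$ this is the usual notion \cite[Chapters 7, 8]{McM}. Simplicity and nesting imply that $p_n$ divides $p_{n+1}$. The sets $g^j(J_n)$ are the small Julia sets of \emph{level} $n$. Put
$$\orb(J_n)=\bigcup_{j=0}^{p_n-1}g^j(J_n),\qquad J_\infty=\bigcap_{n\ge1}\orb(J_n),$$
and let $P\subset J_\infty$ be the closure of the set of points $g^k(c)$, where $k\ge1$ and $c$ is a critical point lying in $J_\infty$. The Lyapunov exponent of an invariant probability measure is $\chi(\mu)=\int\log\|g'\|\,d\mu$, the norm being spherical.

For quadratic polynomials, Levin and Przytycki showed that $J_\infty$ contains no hyperbolic set \cite{LP1}. In \cite{LP2} they proved that it carries no invariant measure of positive exponent, provided infinitely many renormalizations are satellite. They conjectured that this proviso is unnecessary, and noted that it can be dropped when the Julia set is locally connected. We prove the conjecture, for all rational maps.

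\begin{theorem}\label{thm:main}
Let $g$ be an infinitely renormalizable rational map. Then every invariant probability measure $\mu$ of $g:J_\infty\to J_\infty$ satisfies
$$\chi(\mu)=0\quad\text{and}\quad\supp\mu\subset P.$$
\end{theorem}

Theorem \ref{thm:main} is deduced from a statement about single orbits. Let $(x_t)_{t\in\Z}$ be an orbit, $g(x_t)=x_{t+1}$. A time $t$ is \emph{$r$-regular} if for every $s<t$ there is a holomorphic branch of $g^{-(t-s)}$ on the disk $B(x_t,r)$ that takes $x_t$ to $x_s$.

\begin{theorem}\label{thm:orbit}
Let $g$ be an infinitely renormalizable rational map, let $(x_t)_{t\in\Z}$ be an orbit in $J_\infty$, and let $r>0$. Then the $r$-regular times have density zero in $\N$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:orbit} extends the result of \cite{LP1} to rational maps, because for small $r$ all times are $r$-regular along an orbit in a hyperbolic set. There are recent parallel results for Lebesgue measure: for $z^d+c$, Lim \cite{Lim}, following Petersen \cite{Pet}, showed that $J_\infty\setminus P$ and each component of $J_\infty$ have zero area. We do not use these results. We also do not decide whether $J_\infty$ carries only one invariant measure.
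\end{remark}

Shen asked whether a polynomial which is infinitely renormalizable around a critical value can have positive upper exponent at that value; see \cite[Section 1]{LP2}. With simple renormalizations, as in \cite{LP2}, the answer is no.

\begin{coro}\label{cor:growth}
Let $g$ be an infinitely renormalizable rational map. For every $\epsilon>0$ there are $n$ and $k_0$ such that
$$\|(g^k)'(x)\|\le e^{\epsilon k}\quad\text{for all }x\in\orb(J_n)\text{ and }k\ge k_0.$$
In particular, $\limsup_k\frac1k\log\|(g^k)'(x)\|\le0$ at every $x\in J_\infty$, and the exponents of the periodic orbits in $\orb(J_n)$ tend to zero uniformly as $n\to\infty$.
\end{coro}

\begin{coro}\label{cor:uni}
Let $f(z)=z^d+c$ be infinitely renormalizable. Then
$$\lim_{k\to\infty}\frac1k\log|(f^k)'(c)|=0.$$
Moreover, an ergodic invariant probability measure $\mu$ on the Julia set of $f$ satisfies either $\mu(J_\infty)=0$ and $\chi(\mu)>0$, or $\supp\mu\subset P$ and $\chi(\mu)=0$.
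\end{coro}

The two theorems are proved in Sections \ref{s:prel}--\ref{s:proof}, and the corollaries in Section \ref{s:cor}.

By straightening, it is enough to treat a polynomial $f$. Our starting point comes from \cite[Corollary 5.5]{LPS} and \cite[Section 5]{LP2}: at a regular time, the component of $J_\infty$ through $x_t$ has definite size. If regular times had positive density, a definite proportion of the $p_n$ small Julia sets of level $n$ would therefore cross one fixed annulus.

From there the argument differs from that of \cite{LP2}, and it makes no distinction between primitive and satellite levels. By a theorem of Goldberg and Milnor \cite{GM}, the small Julia sets are separated by external rays fixed by $F=f^{p_n}$. A length--area count shows that in most of the strips between them the Green function is smaller than $1/\deg F$, and that $F$ moves points there very little. It follows that the inverse branches along the orbit take the rays bounding these strips to periodic rays again. This produces a periodic ray which passes, at a very low level of the Green function, through a number of scales proportional to $p_n$ around one point of the orbit. Two images of that ray bound another thin strip. On it $F$ is close to the identity and commutes with a strongly contracting inverse branch, which is impossible.

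The length--area method is classical. In dynamics it underlies the Pommerenke--Levin--Yoccoz inequality \cite{H}, and the use of many long parallel strips is in the spirit of \cite{Kahn}.

\section{Preliminaries}\label{s:prel}

In (A) and (B), $f$ is a polynomial of degree $d\ge2$ with connected Julia set $J$, all of whose periodic points in $\C$ are repelling. Then $J$ equals the filled Julia set and has no interior.

\medskip
{\bf (A)}. Let $\Phi:\C\setminus J\to\{|w|>1\}$ be a B\"ottcher map, $\Phi\circ f=\Phi^d$. The Green function $G=\log|\Phi|$, extended by zero to $J$, is continuous and satisfies $G\circ f=d\,G$. We call $G(z)$ the \emph{level} of the point $z$. Put
$$\Psi(\zeta)=\Phi^{-1}(e^\zeta),\qquad \re\zeta>0.$$
The (external) rays are the curves $\Psi((0,\infty)+i\theta)$.

We use the following standard facts; see \cite[\S18]{Mi} and \cite[Chapter 6]{McM}. Every periodic ray lands at a periodic point. Every periodic point $b$ is the landing point of a finite nonempty set of rays, and these are periodic with a common period. Together with $b$ they cut the plane into \emph{sectors}, each of which contains exactly one component of $J\setminus\{b\}$.

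Let $F=f^p$, and let $\Sigma$ be the union of the rays fixed by $F$ and their landing points. The components of $\C\setminus\Sigma$ are the \emph{basic regions} of $F$. Two points lie in different basic regions exactly when they lie in different sectors at some fixed point of $F$ belonging to $\Sigma$. Since all fixed points are repelling, the theorem of Goldberg and Milnor \cite[Theorem 3.3]{GM} reads as follows: \emph{each basic region contains exactly one fixed point of $F$.}

\medskip
{\bf (B)}. Suppose in addition that $f$ is infinitely renormalizable.

\begin{lemma}\label{l:basic}
Let $W$ be a basic region of $F=f^{p_n}$ which meets a small Julia set $K$ of level $n$. Then the fixed point of $F$ in $W$ belongs to $K$ and separates $K$. Consequently $W$ meets no other small Julia set of level $n$.
\end{lemma}

\begin{proof}
By the straightening theorem \cite{DH}, a homeomorphism $\phi$ conjugates $F$ near $K$ to a polynomial $Q$ near its filled Julia set. The cycles of $Q$ are repelling, so (A) applies to $Q$.

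If a ray fixed by $F$ lands at $b\in K$, then a ray fixed by $Q$ lands at $\phi(b)$. Indeed, $\phi$ takes the end of the given ray to a curve in the basin of infinity of $Q$ which lands at $\phi(b)$ and is mapped over itself by $Q$. By Lindel\"of's theorem this curve determines a ray of $Q$ landing at $\phi(b)$, and that ray is fixed.

Choose $x\in K\cap W$ not fixed by $F$. The basic region of $Q$ containing $\phi(x)$ contains a fixed point $\phi(\alpha)$. No fixed ray of $Q$ lands there. Hence at least two rays do, so that $\alpha$ separates $K$. Also $\alpha\notin\Sigma$, by the previous paragraph.

Suppose that $\alpha\notin W$. Then $x$ and $\alpha$ lie in different sectors at a fixed point $b\in\Sigma$. So $b\in K$, and $x,\alpha$ lie in different components of $K\setminus\{b\}$. The rays of $Q$ landing at $\phi(b)$ are then fixed and separate $\phi(x)$ from $\phi(\alpha)$, contrary to the choice of $\alpha$. Thus $\alpha\in W$. The last assertion follows from simplicity.
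\end{proof}

\begin{lemma}\label{l:noper}
$J_\infty$ contains no periodic point.
\end{lemma}

\begin{proof}
Let $b\in J_\infty$ have period $k$, and let $v$ rays land at $b$. At least $p_n/k$ small Julia sets of level $n$ contain $b$. A small neighbourhood of $b$ meets at most $v$ basic regions of $f^{p_n}$, and each of these small Julia sets meets one of those regions. By Lemma \ref{l:basic}, $p_n/k\le v$ for all $n$, which is absurd.
\end{proof}

Hence a point $x\in J_\infty$ lies in exactly one small Julia set $J_{n,x}$ of level $n$, and $f(J_{n,x})=J_{n,f(x)}$. These sets decrease with $n$, and
$$K_x=\bigcap_n J_{n,x}$$
is a continuum in $J_\infty$. Note that $J_\infty$ is disjoint from every periodic ray and its landing point.

\medskip
{\bf (C)}. We now reduce Theorem \ref{thm:orbit} to polynomials. Let $g$ be an infinitely renormalizable rational map. A cycle in $\orb(J_n)$ of period less than $p_n$ passes through a point common to two small Julia sets, so it is repelling. Since $g$ has finitely many critical points and finitely many non-repelling cycles, there is $n_0$ such that all cycles in $\orb(J_{n_0})$ are repelling and all critical points in $\orb(J_{n_0})$ belong to $J_\infty$.

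Put $q=p_{n_0}$, and let $g^q:U\to U'$ be the renormalization with filled Julia set $J_{n_0}$. After shrinking $U$ and $U'$, a homeomorphism $\phi$ defined near $\overline{U'}$ conjugates it to a polynomial $f$ as in (A). In particular $J_{n_0}$, and hence $J_\infty$, lies in the Julia set of $g$. The sets $\phi(J_n)$, $n>n_0$, come from simple renormalizations of $f$ of periods $p_n/q$. Let $\phi(X)$ be the corresponding set $J_\infty$ of $f$.

By compactness, $J_\infty=\bigcup_{i=0}^{q-1}g^i(X)$. By Lemma \ref{l:noper} this set has no periodic points, and therefore $J_\infty\cap J_{n_0}=X$. By the choice of $n_0$,
\begin{equation}\label{e:cv}
\text{all critical values of all iterates of }g^q:U\to U'\text{ lie in }P\cap X.
\end{equation}

Now let $(x_t)$ be an orbit in $J_\infty$. The times with $x_t\in J_{n_0}$ form one residue class modulo $q$. If $t$ is $r$-regular, then the last time $t'\le t$ in this class is $r'$-regular, where $r'>0$ depends only on $r$, $q$ and the Lipschitz constant of $g$. We may assume that the $r'$-neighbourhood of $J_{n_0}$ lies in $U'$. The pullbacks of $B(x_{t'},r')$ along the orbit by iterates of $g^q$ then stay in $U$, and $\phi$ carries them to univalent pullbacks for $f$. As $\phi^{-1}$ is uniformly continuous, regular times of positive upper density for $g$ give regular times of positive upper density for $f$.

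\emph{So it suffices to prove Theorem \ref{thm:orbit} for an infinitely renormalizable polynomial $f$ as in {\rm(A)} whose critical values all lie in $J_\infty$. We fix such an $f$.}

\medskip
{\bf (D)}. Fix a level $n$, and put $p=p_n$ and $F=f^p$. Let $K$ be a small Julia set of this level. If $f(K)$ contains no critical value, then, being full and connected, it has a simply connected neighbourhood without critical values. Hence
\begin{equation}\label{e:inj}
\text{$K$ is a component of $f^{-1}(f(K))$, and $f$ is injective on $K$.}
\end{equation}
At most $d-1$ small Julia sets of level $n$ contain a critical value. So the degree of the renormalization is at most $d_*=d^{\,d-1}$, and each small Julia set contains at most $d_*$ fixed points of $F$.

Call a fixed point $b\in\Sigma$ of $F$ \emph{essential} if at least two sectors at $b$ meet $J_\infty$. Let $\mathcal G$ be the union of the essential points and all rays landing at them. The components of $\C\setminus\mathcal G$ are called \emph{cells}. The boundary of a cell consists of finitely many disjoint \emph{walls}. A wall is a pair of rays together with their common landing point, its \emph{vertex}. The closure of a cell is simply connected, and a ray lies on the boundary of at most two cells. For $x\in J_\infty$, let $V(x)$ be the cell containing $x$. It contains $K_x$.

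\begin{lemma}\label{l:cells}
\begin{enumerate}
\item $f(\mathcal G)\subset\mathcal G$.
\item $V(x)\cap J_\infty\subset J_{n,x}$ for every $x\in J_\infty$.
\item The cells that meet $J_\infty$ have at most $3d_*p$ walls altogether.
\item Let $x\in J_\infty$ and $y=f(x)$, and suppose that $J_{n,y}$ contains no critical value. Then there is a continuous branch of $f^{-1}$ on $\overline{V(y)}$ taking $y$ to $x$. It maps $V(y)$ into $V(x)$, and $J_{n,y}\cap\overline{V(y)}$ into $J_{n,x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b$ be essential, and suppose that $J_\infty$ lies in a single sector at $f(b)$. The complement of this sector is a closed wedge which contains all rays landing at $f(b)$. It misses $J_\infty$, so it contains no critical value. The branch of $f^{-1}$ taking $f(b)$ to $b$ maps it onto a closed wedge which misses $J_\infty$ and contains all rays landing at $b$. So $J_\infty$ lies in a single sector at $b$, a contradiction.

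(2) A point of $\Sigma$ whose rays separate two points of $J_\infty$ is essential. So two points of $J_\infty$ in the same cell lie in the same basic region, and Lemma \ref{l:basic} applies.

(3) By Lemma \ref{l:basic}, each cell that meets $J_\infty$ contains a fixed point of $F$ in $\orb(J_n)$. So there are $L\le d_*p$ such cells. Consider the tree whose nodes are the cells and the essential points, in which a cell is joined to the vertices of its walls. Take the subtree spanned by these $L$ cells. It contains all edges issuing from them, because the vertices of walls are essential, and it has at most $L$ leaves. In a finite tree, the degrees of any $L$ nodes add up to at most $2L$ plus the number of leaves.

(4) By (2), $\overline{V(y)}$ contains no critical value, so the branch exists. By (1) it maps $V(y)$ into $V(x)$. The set $J_{n,y}\cap\overline{V(y)}$ is connected: it is the image of $J_{n,y}$ under the continuous map that collapses the part of $J_{n,y}$ behind each wall to the vertex of that wall. Now apply \eqref{e:inj}.
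\end{proof}

\medskip
{\bf (E)}. \emph{From now on, and until the end of its proof, we suppose that Theorem \ref{thm:orbit} fails for $f$ and an orbit $(x_t)$ in $J_\infty$.} Write
$$D_a=\{|z|<a\},\qquad A_{a,b}=\{a<|z|<b\}.$$

\begin{lemma}\label{l:E}
After an affine change of coordinate, there is a set $E\subset\N$ of positive upper density such that the following hold for every $t\in E$.
\begin{enumerate}
\item[(E1)] $x_t\in D_1$, and for each $s<t$ there is a univalent branch $h_{t,s}$ of $f^{-(t-s)}$ on $D_{10}$ with $h_{t,s}(x_t)=x_s$.
\item[(E2)] If $s\in E$ and $s<t$, then $h_{t,s}(D_{10})\subset D_1$.
\item[(E3)] $K_{x_t}\not\subset D_{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the $r$-regular times have positive upper density, with $r$ now a Euclidean radius. Some disk of radius $r/50$ contains $x_t$ for a set $E'$ of $r$-regular times of positive upper density. Normalize this disk to be $D_{1/2}$. The branches $h_{t,s}$, $t\in E'$, are then defined on $D_{20}$ and uniformly bounded there.

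As $t-s\to\infty$, every limit of these branches takes values in $\{G=0\}=J$, and so is constant. Hence there is $N$ such that $h_{t,s}(D_{10})$ has diameter less than $1/2$ whenever $t-s\ge N$. Let $E$ consist of every $N$-th element of $E'$. This gives (E1) and (E2).

If (E3) fails, then $K=J_{n,x_t}\subset D_{10}$ for some $n$. The set $K$ is connected, is mapped to itself by $f^{p_n}$, and contains $x_{t-p_n}$. So it lies in the component $h_{t,t-p_n}(D_{10})$ of $f^{-p_n}(D_{10})$. Then $f^{p_n}$ is injective on $K$, which is false.
\end{proof}

\section{External rays at low levels}\label{s:rays}

In this section $p$ is any large integer and $F=f^p$. The symbol $o(p)$ stands for a bound which depends only on $f$ and $p$, and whose ratio to $p$ tends to zero. Put
$$m(\delta)=\area\{0<G<\delta\}.$$
These sets have finite area and decrease to the empty set, so $m(\delta)\to0$ as $\delta\to0$. This holds whether or not $J$ has zero area.

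The \emph{collar} of an arc of a ray, $\gamma=\Psi([a,b]+i\theta)$ with $0<a<b\le1$, is the set
$$C(\gamma)=\Psi\Big(\bigcup_{a\le x\le b}B(x+i\theta,x/2)\Big).$$
It is connected, and $a/2<G<2b$ on it.

\begin{lemma}\label{l:la}
The collar lies within distance $2\sqrt{m(2b)}$ of $\gamma$, and
$$\length(\gamma)^2\le2\log(b/a)\,\area C(\gamma).$$
\end{lemma}

\begin{proof}
The map $\Psi$ is injective on the half-strip $|\im\zeta-\theta|<\pi$, and $|\Psi'|^2$ is subharmonic. For $\zeta\in B(x+i\theta,x/2)$, the mean value inequality on $B(\zeta,x/4)$ gives $|\Psi'(\zeta)|\le(4/x)\sqrt{m(2b)/\pi}$. This proves the first claim. Similarly,
$$x\,|\Psi'(x+i\theta)|^2\le\frac4{\pi x}\iint_{B(x+i\theta,x/2)}|\Psi'|^2.$$
A point $\zeta$ belongs to $B(x+i\theta,x/2)$ only if $\frac23\re\zeta<x<2\re\zeta$. Integrating in $x$, we get
$$\int_a^b x\,|\Psi'(x+i\theta)|^2\,dx\le\frac{4\log3}{\pi}\,\area C(\gamma)\le2\area C(\gamma).$$
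The second claim follows by the Cauchy--Schwarz inequality.
\end{proof}

If $z$ lies on a ray fixed by $F$, let $[z,F(z)]$ be the arc of that ray from $z$ to $F(z)$. Call the ray \emph{slow} if $\length[z,F(z)]\le1/4$ for all of its points $z$ with $G(z)\le d^{-2p}$.

\begin{lemma}\label{l:slow}
All but $o(p)$ of the rays fixed by $F$ are slow.
\end{lemma}

\begin{proof}
A fixed ray which is not slow contains an arc of length greater than $1/4$ with $b/a=d^p$ and $b\le d^{-p}$. Its collar has area at least $1/(32p\log d)$ and lies in $\{0<G<2d^{-p}\}$. The arguments of distinct fixed rays differ by at least $2\pi/(d^p-1)$, so these collars are disjoint. Their number is therefore at most $32\,p\log d\cdot m(2d^{-p})$.
\end{proof}

A \emph{crossing arc} is a simple arc which joins the two boundary circles of $A_{1,9}$ and otherwise lies in $A_{1,9}$. A family of $N\ge2$ disjoint crossing arcs cuts the annulus into $N$ quadrilaterals, called \emph{gaps}. A gap $T$ is \emph{$k$-thin} if
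$$\area T\le81\pi/\sqrt p\qquad\text{and}\qquad G\le d^{-kp}\ \text{ on }T\cap A_{2,8}.$$

\begin{lemma}\label{l:thin}
Let $k\in\{2,4\}$. For any family of at least two disjoint crossing arcs on which $G\le d^{-(k+1)p}$, all but $o(p)$ of the gaps are $k$-thin.
\end{lemma}

\begin{proof}
At most $\sqrt p$ gaps violate the condition on the area. Fix $\delta\in(0,1)$ with $2\sqrt{m(2\delta)}<1/2$, and let $p$ be so large that $d^{-kp}<\delta/2$.

Let $T$ be a gap containing a point $z\in A_{2,8}$ with $G(z)>d^{-kp}$. Follow the ray through $z$ towards infinity, and stop as soon as the level is at least $\delta$ or the distance from $z$ is $1/2$. The resulting arc $\gamma$, possibly a point, is too high to meet the crossing arcs, so it lies in $T$.

Suppose that $\gamma$ reaches a point of level at least $\delta$. By uniform continuity of $G$, the gap $T$ contains a disk about this point whose radius depends only on $\delta$. So the number of such gaps is at most a constant $C(\delta)$.

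Otherwise $\length(\gamma)\ge1/2$, and the levels on $\gamma$ lie between $d^{-kp}$ and $\delta$. By Lemma \ref{l:la}, its collar lies in $A_{1,9}$ and has area at least $1/(8kp\log d)$. On the collar we have $d^{-kp}/2<G<2\delta$. So it misses the crossing arcs and lies in $T\cap\{0<G<2\delta\}$. The number of such gaps is at most $8kp\log d\cdot m(2\delta)$.

Since $\delta$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{lemma}\label{l:id}
The following holds for all large $p$. Let $T\subset A_{1,9}$ be an open set of area at most $162\pi/\sqrt p$. Suppose that $G\le d^{-2p}$ on $T\cap A_{2,8}$, and that $\partial T\cap A_{2,8}$ lies in the union of the slow rays and their landing points. Then
$$|F(z)-z|<1/2\qquad\text{for all }z\in\overline T\cap\overline{A_{3,7}}.$$
\end{lemma}

\begin{proof}
The function $\log^+(4|F(z)-z|)$ is continuous and subharmonic, and it vanishes on $\partial T\cap A_{2,8}$. Let $u$ be equal to this function on $T\cap A_{2,8}$, and to zero on $A_{2,8}\setminus T$. Then $u$ is subharmonic in $A_{2,8}$.

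On $T\cap A_{2,8}$ we have $G\circ F\le1$. So $u\le M$, with $M$ independent of $p$. For $z\in\overline{A_{3,7}}$, the mean value inequality on $B(z,1)$ gives $u(z)\le162M/\sqrt p$. This is less than $\log2$ for large $p$.
\end{proof}

\section{Lemmas}\label{s:lemmas}

The first lemma describes the configuration that will give the contradiction.

\begin{lemma}\label{l:spoke}
Fix $\eta>0$, let $p$ be large enough, and put $F=f^p$. There is no set $E^*\subset E$, with $\#E^*\ge\eta p$ and $\max E^*-\min E^*<p$, that admits arcs $\gamma_t$, $t\in E^*$, with the following properties.
\begin{enumerate}
\item[(a)] The arc $\gamma_t$ starts in $D_1$ and ends when it first meets $\partial D_9$, and $G\le d^{-3p}$ on it.
\item[(b)] The arcs $\gamma_t$ lie on pairwise distinct rays fixed by $F$.
\item[(c)] $h_{t',t}(\gamma_{t'})\subset\gamma_t$ whenever $t<t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
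Suppose that such arcs exist. Each $\gamma_t$ ends with a crossing arc, and these crossing arcs are disjoint. By Lemmas \ref{l:slow} and \ref{l:thin}, there is a $2$-thin gap $T$ whose two sides belong to arcs $\gamma_t$ and $\gamma_{t'}$, $t<t'$, lying on slow rays. Some arc $\sigma\subset\overline T$ of the circle $\partial D_5$ joins these two sides. The set
$$Y=\gamma_t\cup\sigma\cup\gamma_{t'}\subset\overline{D_9}$$
is connected. By slowness and Lemma \ref{l:id}, $|F(z)-z|<1/2$ on $Y$. Hence $Y$ lies in a component $Z$ of the open set $D_{10}\cap F^{-1}(D_{10})$.

Put $h=h_{t',t}:D_{10}\to D_1$. For $z\in\gamma_{t'}$, the arc $[z,F(z)]$ lies in $D_{10}$, and by (c) the map $h$ takes it into the ray containing $\gamma_t$. So $h(F(z))$ and $F(h(z))$ lie on the same ray and have the same level, and therefore coincide. By the identity theorem,
$$F\circ h=h\circ F\quad\text{on }Z.$$
It follows that $h(Z)\subset D_{10}\cap F^{-1}(D_{10})$. Since $h(Z)$ is connected and meets $\gamma_t$, we get $h(Z)\subset Z$. Hence $F\circ h^k=h^k\circ F$ on $Z$ for all $k\ge1$.

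Let $a\in D_1$ be the attracting fixed point of $h$, and put $\lambda=h'(a)$. Then $0<|\lambda|\le1/9$ by Cauchy's estimate. The Koenigs function $\kappa=\lim_k\lambda^{-k}(h^k-a)$ is univalent on $D_{10}$. Letting $k\to\infty$ in the last identity, we find that $F(a)=a$ and
\begin{equation}\label{e:lin}
\kappa(F(z))=F'(a)\,\kappa(z),\qquad z\in Z.
\end{equation}
The point $a$ is also fixed by $f^N$, where $N=t'-t<p$, with multiplier $1/\lambda$. So $|F'(a)|=|\lambda|^{-p/N}\ge9$.

Now take $z\in\gamma_t$ with $|z-a|=3$. Then $|F(z)-a|\le4$. Koebe's growth theorem for $\kappa$ on $B(a,9)\subset D_{10}$ gives
$$\frac{|\kappa(F(z))|}{|\kappa(z)|}\le\frac{4/9}{(5/9)^2}\cdot\frac{(4/3)^2}{1/3}=\frac{192}{25}<9.$$
This contradicts \eqref{e:lin}.
\end{proof}

The second lemma uses the renormalizations. Let $p=p_n$ and $F=f^p$, and write $V_t=V(x_t)$ for the cells of level $n$. By Lemma \ref{l:cells}(2), these cells are distinct for any $p$ consecutive values of $t$.

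A wall of $V_t$ has many preimages under $f^{t-s}$, and only one of them is periodic. We show that, for most $t$, the branch along the orbit selects the periodic preimage of a suitable wall.

\begin{lemma}\label{l:walls}
Let $I$ be an interval of at most $p=p_n$ integers such that no set $J_{n,x_t}$, $t\in I$, contains a critical value. Then for all but $o(p)$ times $t\in E\cap I$ there are a point $w_t\in A_{4,6}$ with $G(w_t)\le d^{-4p}$, and walls $\Gamma_{t,s}$ of $V_s$ for $s\in I$, $s<t$, such that
$$h_{t,s}(w_t)\in\Gamma_{t,s},\qquad f^{s'-s}(\Gamma_{t,s})=\Gamma_{t,s'}\quad\text{for }s<s'<t.$$
\end{lemma}

\begin{proof}
We may assume that $n$ is large and that $\#(E\cap I)\ge3$.

\smallskip
\emph{Step 1. Thin strips.} For $t\in E\cap I$, let $S_t$ be the component of $K_{x_t}\cap\overline{D_9}$ containing $x_t$. By (E3) it reaches $\partial D_9$. Choose $\epsilon<1/2$ so small that the $\epsilon$-neighbourhood $O_t$ of $S_t$ lies in $V_t\cap\{G<d^{-5p}\}$. The open set $O_t$ is connected, so it contains a polygonal crossing arc $\Lambda_t$. These arcs are pairwise disjoint.

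Let $T_t$ be the component of $V_t\cap A_{1,9}$ containing $\Lambda_t\cap A_{1,9}$. It misses the other arcs, so it lies in the union of $\Lambda_t$ and the two adjacent gaps. A point of $\Lambda_t\cap\partial D_5$ is within distance $\epsilon$ of a point $z_t\in S_t$. Then $z_t\in T_t$ and $4.5<|z_t|<5.5$.

By Lemmas \ref{l:slow} and \ref{l:thin}, for all but $o(p)$ times $t$ both gaps adjacent to $\Lambda_t$ are $4$-thin and all rays in $\partial V_t$ are slow. Here we use that the cells $V_t$ are distinct and that a ray bounds at most two cells. Fix such a $t$, and let $\Omega$ be the component of $T_t\cap A_{3,7}$ containing $z_t$. Then $\partial\Omega\subset\partial V_t\cup\partial A_{3,7}$. Lemma \ref{l:id}, applied to $T_t$, gives
\begin{equation}\label{e:omega}
G(z)\le d^{-4p}\quad\text{and}\quad|F(z)-z|<1/2\qquad\text{for }z\in\overline\Omega.
\end{equation}

Take a circle $|z|=\mathrm{const}$ in $A_{4,6}$ which meets $\Omega$ and contains no fixed point of $F$. It meets the other crossing arcs, so it leaves $V_t$. Following it from a point of $\Omega$ until it first does so, we find a point $w_t\in\overline\Omega\cap A_{4,6}$ on a ray of some wall $\Gamma$ of $V_t$.

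\smallskip
\emph{Step 2. The point $y=F(z_t)$ belongs to $\Omega$.} By \eqref{e:omega}, $y\in A_{4,6}$. Also $y\in J_\infty$, so $y\notin\partial V_t$.

For $w\in\partial\Omega\cap\partial V_t$ and $0\le\tau\le1$, let $H_\tau(w)$ be the point of level $d^{\tau p}G(w)$ on the ray through $w$. If $w$ is a vertex, put $H_\tau(w)=w$. Then $H_\tau(w)\in\partial V_t$, and $|H_\tau(w)-w|\le1/4$ by slowness. On the whole of $\partial\Omega$ put $H_0=\mathrm{id}$ and $H_1=F$. By Tietze's theorem, applied to $H_\tau(w)-w$, these data extend to a homotopy on $\partial\Omega\times[0,1]$ with $|H_\tau(w)-w|\le1/2$.

The homotopy avoids $y$. Indeed, points of $\partial V_t$ stay in $\partial V_t$, and points of $\partial A_{3,7}$ are at distance greater than $1$ from $y$. So the Brouwer degrees agree:
$$\deg(\mathrm{id},\Omega,y)=\deg(F,\Omega,y).$$
The right side is positive, because $F$ is holomorphic and $F(z_t)=y$. Hence $y\in\Omega$.

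\smallskip
\emph{Step 3. The branch along the orbit commutes with $F$.} Let $s\in I$, $s<t$, and put $h=h_{t,s}$. Iterating Lemma \ref{l:cells}(4), we obtain a continuous branch $\tilde h$ of $f^{-(t-s)}$ on $\overline{V_t}$ with
$$\tilde h(x_t)=x_s,\qquad\tilde h(V_t)\subset V_s,\qquad\tilde h(J_{n,x_t}\cap\overline{V_t})\subset J_{n,x_s}.$$
The set $O_t\cup\Omega$ is connected, contains $x_t$, and lies in $V_t\cap D_{10}$. So $h=\tilde h$ on $\overline\Omega$.

Both $z_t$ and $y$ lie in $\Omega\cap J_{n,x_t}$. Hence $h(y)$ and $F(h(z_t))$ lie in $J_{n,x_s}$. The map $f^{t-s}$ takes each of them to $y$, and it is injective on $J_{n,x_s}$ by \eqref{e:inj}. Therefore
$$F(h(z_t))=h(F(z_t)).$$
Near $z_t$, the maps $F\circ h$ and $h\circ F$ are lifts of $F$ under $f^{t-s}$, and $f^{t-s}$ is locally injective at $h(y)$. So they agree near $z_t$. They then agree on the component of $D_{10}\cap F^{-1}(D_{10})$ containing $z_t$. By \eqref{e:omega} this component contains $\overline\Omega$, and in particular $w_t$.

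\smallskip
\emph{Step 4. The wall pulls back to a wall.} The map $h$ takes the arc $[w_t,F(w_t)]\subset D_{10}$ into a single ray. By Step 3 this ray contains both $h(w_t)$ and $F(h(w_t))$, so it is fixed by $F$. It is one of the two rays of
$$\Gamma_{t,s}:=\tilde h(\Gamma).$$
Hence their common landing point $b'$ is fixed by $F$, and so are both rays.

If $b$ is the vertex of $\Gamma$, then $b'=F(b')=f^{p-(t-s)}(b)$. By Lemma \ref{l:cells}(1), $b'$ is essential. Thus $\Gamma_{t,s}\subset\mathcal G\cap\overline{V_s}=\partial V_s$, and $\Gamma_{t,s}$ is a wall of $V_s$. The relation $f^{s'-s}(\Gamma_{t,s})=\Gamma_{t,s'}$ holds by the construction of the branches $\tilde h$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:orbit}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
We keep the assumptions of (C) and (E), and construct arcs forbidden by Lemma \ref{l:spoke}. Let $p=p_n$ be large. The positive constants $\eta_1,\eta_2,\eta_3$ and $C$ below do not depend on $n$.

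Since $E$ has positive upper density, some interval of $p$ consecutive integers contains at least $\eta_1p$ elements of $E$. For at most $d-1$ times $t$ in this interval, the set $J_{n,x_t}$ contains a critical value. Removing these times leaves at most $d$ intervals. One of them, $I$, contains at least $\eta_1p/d-1$ elements of $E$. Call $t\in E\cap I$ \emph{good} if it satisfies the conclusion of Lemma \ref{l:walls}. There are at least $\eta_2p$ good times.

\smallskip
\emph{One wall at two distant scales.} By Lemma \ref{l:cells}(3), the first half of the good times contains a time $s$ such that $V_s$ has at most $C$ walls. In the second half choose $C+1$ good times, any two of which are separated by at least $\eta_3p$ elements of $E$. Two of them, $t_1<t_2$, give the same wall
$$\Gamma=\Gamma_{t_1,s}=\Gamma_{t_2,s}.$$
Let $\gamma$ be the arc of $\Gamma$ from $w''=h_{t_2,s}(w_{t_2})$ to $w'=h_{t_1,s}(w_{t_1})$. Both endpoints have level at most $d^{-4p}$, so $G\le d^{-4p}$ on all of $\gamma$.

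For $t\in E$, $t>s$, put
$$\Delta_t=h_{t,s}(D_{10}),\qquad\Delta'_t=h_{t,s}(D_1)\Subset\Delta_t.$$
By (E2), for $t<t'$ in $E$ we have $h_{t',s}=h_{t,s}\circ h_{t',t}$, and so $\Delta_{t'}\subset\Delta'_t$. Now $w''\in\Delta_{t_2}$, while $w'\notin\Delta'_{t_1}$ because $|w_{t_1}|>1$. Hence, for every $t\in E\cap(t_1,t_2)$,
\begin{equation}\label{e:cross}
\text{the arc starts in $\Delta'_t$ and ends outside $\Delta_t$.}
\end{equation}

\smallskip
\emph{Passing to one ray.} If $\gamma$ does not contain the vertex $b$ of $\Gamma$, put $\gamma^*=\gamma$. Otherwise let $t_0$ be a median of $E\cap(t_1,t_2)$.

If $b\notin\Delta_{t_0}$, let $\gamma^*$ be the part of $\gamma$ from $w''$ to a point just before $b$. Then $\gamma^*$ satisfies \eqref{e:cross} for all $t\in E\cap(t_0,t_2)$. If $b\in\Delta_{t_0}$, let $\gamma^*$ be the part of $\gamma$ from a point just after $b$ to $w'$. Then $\gamma^*$ satisfies \eqref{e:cross} for all $t\in E\cap(t_1,t_0)$.

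In every case $\gamma^*$ lies on one ray $R\subset\Gamma$, and it satisfies \eqref{e:cross} for all $t$ in a set $E^*\subset E\cap(t_1,t_2)$ with $\#E^*\ge\eta_3p/3$.

\smallskip
\emph{The forbidden arcs.} For $t\in E^*$, let $\gamma^*_t$ be the initial part of $\gamma^*$, up to its first point on $h_{t,s}(\partial D_9)$. Put
$$\gamma_t=f^{t-s}(\gamma^*_t).$$
Since $t-s<p$, these arcs have property (a) of Lemma \ref{l:spoke}. For $t<t'$ we have $\gamma^*_{t'}\subset\gamma^*_t$, which gives (c).

Finally, $\gamma_t$ lies on the ray $f^{t-s}(R)$, which is fixed by $F$ and is contained in $\Gamma_{t_2,t}\subset\partial V_t$. The cells $V_t$ are distinct, and a ray bounds at most two cells. So (b) holds after we discard at most half of $E^*$. For large $n$ this contradicts Lemma \ref{l:spoke} with $\eta=\eta_3/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By ergodic decomposition we may assume that $\mu$ is ergodic. Let $\hat\mu$ be its natural extension, an ergodic shift-invariant measure on the space of orbits $(x_t)_{t\in\Z}$ in $J_\infty$. Theorem \ref{thm:orbit} and Birkhoff's theorem show that, for each $r>0$, the orbits for which the time $0$ is $r$-regular form a $\hat\mu$-null set. Hence
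\begin{equation}\label{e:null}
\text{for $\hat\mu$-almost every orbit, $0$ is not $r$-regular for any $r>0$.}
\end{equation}

If $\chi(\mu)>0$, then by Pesin theory \cite[Theorem 11.2.3]{PU}, for $\hat\mu$-almost every orbit there is $r>0$ such that all inverse branches along the orbit are defined on $B(x_0,r)$. This contradicts \eqref{e:null}. On the other hand, $J_\infty$ lies in the Julia set by (C), and invariant measures on the Julia set have non-negative exponent \cite{Pr}. So $\chi(\mu)=0$.

The set $P$ is closed and forward invariant. If $\supp\mu\not\subset P$, then $\mu(P)=0$ by ergodicity. In the notation of (C), the set $J_{n_0}\setminus P$ then has positive measure. Let $x_0$ be in this set, and let $B(x_0,r)\subset U'\setminus P$. By \eqref{e:cv}, all inverse branches of all iterates of $g^q:U\to U'$ are defined on this disk. So the time $0$ is $r$-regular for every orbit in $J_\infty$ through $x_0$. This again contradicts \eqref{e:null}.
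\end{proof}

\section{Proof of Corollaries \ref{cor:growth} and \ref{cor:uni}}\label{s:cor}

Both deductions follow those in \cite[Section 6]{LP2}.

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Otherwise there are $\epsilon>0$, integers $k_n\to\infty$ and points $y_n\in\orb(J_n)$ with $\|(g^{k_n})'(y_n)\|>e^{\epsilon k_n}$. A subsequence of the measures
$$\frac1{k_n}\sum_{i=0}^{k_n-1}\delta_{g^i(y_n)}$$
converges weakly to an invariant probability measure $\mu$ on $J_\infty$. The function $\log\|g'\|$ is upper semicontinuous and bounded above, so $\chi(\mu)\ge\epsilon$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uni}]
Each set $\orb(J_n)$ contains a critical point, so $0$ and $c$ belong to $J_\infty$. By Corollary \ref{cor:growth}, the upper exponent at $c$ is at most zero. By \cite[Theorem 1.1]{LPS}, the lower exponent of $z^d+c$ at $c$ is non-negative whenever $c$ is not in the basin of an attracting cycle. This applies here, since $c$ is in the Julia set, and the first assertion follows.

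Let $\mu$ be ergodic. If $\mu(J_\infty)>0$, then $\mu(J_\infty)=1$ and Theorem \ref{thm:main} applies. Otherwise there is a disk $B$ centred on the Julia set, with $\mu(B)>0$, such that the concentric disk of twice the radius misses $P$. All branches of $f^{-k}$ are defined on the larger disk. Their limits as $k\to\infty$ are constant, since otherwise a sequence of iterates would be bounded near a point of the Julia set. So there is $k_0$ such that $|(f^k)'(y)|\ge2$ whenever $k\ge k_0$ and $f^k(y)\in B$. A typical orbit visits $B$ with frequency $\mu(B)$. Cutting it at every $k_0$-th visit gives $\chi(\mu)\ge\mu(B)\log2/k_0>0$.
\end{proof}

\end{document}
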